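\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tB}{\widetilde{B}}

\begin{document}

\title[Non-K\"ahler symplectic Fano manifolds]
{Non-K\"ahler simply connected symplectic Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53D35, 57R17; Secondary 14J45, 57K43, 57M12}
\keywords{Monotone symplectic manifolds, Fano manifolds, branched coverings, Dehn twists.}

\maketitle

\section{Introduction}

B. Ozbagci and A. Stipsicz \cite{os} in genus $2$, and M. Korkmaz \cite{k} in
every genus $g\geq 2$, constructed Lefschetz fibrations over $S^2$ with
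fundamental group $\Z\oplus\Z_j$. The free summand keeps these symplectic
$4$-manifolds from being K\"ahler. The torsion, which is produced by the $j$th
power of a Dehn twist, distinguishes infinitely many of them.

One may ask whether symplectic manifolds keep this freedom in the class where
complex geometry is most rigid. A closed symplectic manifold $(X,\omega)$ is
called \emph{monotone}, or \emph{symplectic Fano}, if $c_1(X)$ is a positive
multiple of $[\omega]$. Complex Fano manifolds are simply connected and form
finitely many deformation families in each dimension \cite{kmm}. A monotone
$4$-manifold is diffeomorphic to a del Pezzo surface \cite{oo}. Non-K\"ahler
monotone manifolds are known in dimensions $12$ and higher, where they arise
from twistor spaces of hyperbolic manifolds (A. Reznikov \cite{r}, J. Fine and
D. Panov \cite{fp}). These have infinite fundamental groups. To our knowledge,
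no non-K\"ahler example was known in dimension less than $12$, and no simply
connected one was known in any dimension. See \cite{lp} and \cite{p} for
results on the side of rigidity.

We show that the phenomenon of \cite{os} and \cite{k} occurs among simply
connected monotone manifolds, with the third homology group in the role of the
fundamental group. For each odd $j\geq 1$ we construct such a manifold $X_j$ of
dimension $8$ for which $H_3(X_j;\Z)$ is the direct sum of $\Z\oplus\Z_j$ and a
finite $2$-group. This leads to the following theorem.

\begin{theorem}\label{main}
For every $n\geq 4$, there are infinitely many closed simply connected monotone
symplectic manifolds of dimension $2n$, no two of which are homotopy equivalent,
and none of which is homotopy equivalent to a compact K\"ahler manifold.
\end{theorem}

The manifolds $X_j$ all have the same Chern numbers and the same Betti numbers.
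Thus the boundedness theorem for Fano manifolds has no symplectic analogue in
dimensions $8$ and higher, even if these numbers are fixed and the fundamental
group is trivial. The case of dimension $6$ is not settled here.

The construction runs as follows. There is a complex Fano fourfold which is
singular along a $4$-torus $B$, with transverse singularity $\C^2/\pm1$. An
algebraic smoothing of it determines a complex curve in $B$. We show that every
\emph{symplectic} curve in the same homology class determines a monotone
smoothing as well. Away from the prime $2$, the third homology of this smoothing
is the anti-invariant part of the first homology of a double cover of $B$
branched along the curve. For a complex curve this group vanishes by the
Lefschetz hyperplane theorem. A symplectic curve dual to the symplectic class,
however, need not even be connected. We start from one with three components,
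double it to obtain the group $\Z^2$, and then reglue the double cover by the
$j$th power of a Dehn twist to obtain $\Z\oplus\Z_j$.

Several ingredients come from earlier work. Disconnected symplectic curves dual
to the symplectic class go back to D. McDuff \cite{mc}. Our curve is a variant of
an example in the $4$-torus due to D. Auroux, described by E. Giroux \cite{gi}.
The twisting is the braiding construction of R. Fintushel and R. Stern \cite{fs}
and of D. Auroux, S. Donaldson and L. Katzarkov \cite{adk}. The use of a
disconnected degeneracy locus to create homology is modeled on the example of
M. Artin and D. Mumford \cite{am}.

Section \ref{sec2} proves the smoothing theorem, Section \ref{sec3} constructs
the curves, and Section \ref{sec4} proves Theorem \ref{main}. The characteristic
numbers of $X_j$ are computed in Section \ref{sec5}.

\section{Symplectic hypersurfaces}\label{sec2}

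Let $(Z,\Omega)$ be a symplectic manifold and let $G$ be a smooth section of a
complex line bundle $L$ over $Z$. We call $G$ \emph{positive} if it is transverse
to the zero section, its zero set $X$ is a symplectic submanifold, and the
derivative of $G$ maps the symplectic normal bundle of $X$ to $L$ preserving the
orientation. In this case there is an isomorphism of complex vector bundles
\begin{equation}\label{adj}
TZ|_X\cong TX\oplus L|_X .
\end{equation}
If $Z$ is a surface, a section is positive if and only if all of its zeros are
transverse and have sign $+1$.

Fix a compatible almost complex structure $J$ on $Z$, and a Hermitian metric and
a unitary connection on $L$. Write $\nabla G=\partial G+\dbar G$ for the
decomposition into complex linear and antilinear parts. The following criterion
is due to Donaldson \cite{d}.

\begin{lemma}\label{criterion}
A section $G$ is positive if and only if $|\dbar G|<|\partial G|$ at every zero
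of $G$.
\end{lemma}

\begin{proof}
Let $\dim Z=2m$. At a zero of $G$, write $\nabla G=\alpha+i\beta$ in a unitary
frame of $L$, where $\alpha$ and $\beta$ are real covectors. Then
$|\partial G|^2-|\dbar G|^2$ is a positive constant times the ratio
$\alpha\wedge\beta\wedge\Omega^{m-1}/\Omega^m$. This ratio is positive exactly
when $\ker\alpha\cap\ker\beta$ is a symplectic subspace of codimension $2$ and
$\alpha\wedge\beta$ is positive on its symplectic complement.
\end{proof}

The next theorem smooths a hypersurface that is singular along a submanifold
$B$. The perturbation is not required to be close to a holomorphic one.

\begin{theorem}\label{smoothing}
Let $Z$ be compact, possibly with boundary, and let $G$ be a section of $L$ with
no zeros on $\partial Z$. Let $B\subset G^{-1}(0)$ be a closed $J$-complex
submanifold, and let $d$ denote the distance to $B$. Suppose that
\begin{enumerate}
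\item[$(a)$] $|\dbar G|<|\partial G|$ on $G^{-1}(0)\setminus B$; and
\item[$(b)$] $\nabla G$ vanishes on $B$, and near $B$ we have
$|\dbar G|=O(d^2)$ and $|\nabla G|\geq c\,d$ for some constant $c>0$.
\end{enumerate}
Let $F$ be a section of $L$ such that
\begin{enumerate}
\item[$(c)$] $F|_B$ is positive on $(B,\Omega|_B)$, and at each zero of $F|_B$
the derivative $\nabla F$ vanishes on the normal space $(TB)^\perp$.
\end{enumerate}
Then $G-\eps F$ is positive for all sufficiently small $\eps>0$.
\end{theorem}

\begin{proof}
Suppose not. By Lemma \ref{criterion}, there are positive numbers $\eps_k\to 0$
and zeros $p_k$ of $G_k=G-\eps_kF$ such that
\begin{equation}\label{bad}
|\partial G_k(p_k)|\leq|\dbar G_k(p_k)|.
\end{equation}
We may assume that $p_k$ converges to a point $p$. Then $G(p)=0$ and
$|\partial G(p)|\leq|\dbar G(p)|$, so that $p\in B$ by $(a)$. Put $d_k=d(p_k)$.
By (\ref{bad}) and $(b)$,
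\[
0\geq c\,d_k-O(d_k^2)-O(\eps_k).
\]
Hence $d_k=O(\eps_k)$. Since $G$ vanishes to second order along $B$, we get
$\eps_kF(p_k)=G(p_k)=O(\eps_k^2)$. Therefore $F(p)=0$.

The linear maps $\eps_k^{-1}\nabla G(p_k)$ are bounded. After passing to a
subsequence, they converge to a linear map $A:T_pZ\to L_p$. This map is complex
linear, because $|\dbar G(p_k)|=O(\eps_k^2)$. It vanishes on $T_pB$, because the
derivative of $G$ along a vector field tangent to $B$ is $O(d^2)$. On the other
hand, $\nabla F(p)$ vanishes on $(T_pB)^\perp$. Both $T_pB$ and $(T_pB)^\perp$
are $J$-invariant. Dividing (\ref{bad}) by $\eps_k$, squaring and passing to the
limit, we find
\[
|A|^2+|\partial (F|_B)(p)|^2\leq|\dbar (F|_B)(p)|^2 .
\]
By Lemma \ref{criterion}, this contradicts the positivity of $F|_B$.
\end{proof}

\section{Symplectic curves in the $4$-torus}\label{sec3}

From now on, homology has coefficients in $R=\Z[1/2]$ unless other coefficients
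are shown. If an involution acts on a finite complex $W$, then $H_*(W)$ is the
direct sum of its invariant part $H_*(W)^+$ and its anti-invariant part
$H_*(W)^-$. The invariant part is the homology of the quotient space.

Let $B=\R^4/\Z^4$, with coordinates $y_1,\ldots,y_4$ and symplectic form
\[
\omega=4\,dy_1\wedge dy_2+4\,dy_3\wedge dy_4 .
\]
Let $M$ be the complex line bundle over $B$ with $c_1(M)=[\omega]$. A positive
section $f$ of $M^2$ determines a closed $4$-manifold
\[
\tB(f)=\{\,w\in M \mid w^2=f\,\}.
\]
This is a double cover of $B$ branched along the zero set of $f$, with covering
involution $w\mapsto -w$.

Let $D=\{\zeta\in\C\mid |\zeta|\leq 2\}$.

\begin{lemma}\label{curve}
There is a smooth symplectic curve $C\subset B$, Poincar\'e dual to $[\omega]$,
with exactly three components $C_1,C_2,C_3$, and there is an embedded copy $K$ of
$S^1\times[0,1]\times D$ in $B$, with coordinates $(y_2,\tau,\zeta)$, such that
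the following hold:
\begin{enumerate}
\item[$(a)$] each map $H_1(C_k)\to H_1(B)$ is surjective;
\item[$(b)$] $C_1$ misses $K$, while $C_2\cap K=\{\zeta=1\}$ and
$C_3\cap K=\{\zeta=-1\}$; and
\item[$(c)$] for every smooth path $z(\tau)$ in the interior of $D$, the function
$\zeta-z(\tau)$ is a positive section of the trivial line bundle over $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The circle-valued functions
\[
x_1=4y_1+y_3-y_4,\quad x_2=y_2-y_3-y_4,\quad x_3=y_3,\quad x_4=y_4
\]
define an orientation-preserving covering $B\to\R^4/\Z^4$ of degree $4$. Write
$dx_{il}=dx_i\wedge dx_l$. Substitution shows that
\begin{equation}\label{six}
\omega=(dx_{12}+2\,dx_{34})+(dx_{13}+dx_{42})+(dx_{14}+dx_{23}).
\end{equation}
The three products $dx_{12}\wedge dx_{34}$, $dx_{13}\wedge dx_{42}$ and
$dx_{14}\wedge dx_{23}$ are all equal to the positive volume form
$dx_1\wedge dx_2\wedge dx_3\wedge dx_4$.

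For $p\in\R^4/\Z^4$, let $T_{il}(p)=\{x_i=p_i,\ x_l=p_l\}\subset B$, cooriented by
$dx_{il}$. It is a finite union of parallel linear tori and is dual to $dx_{il}$.
For each of the six pairs $il$ in (\ref{six}) we have $\omega\wedge dx_{il}>0$.
Hence $T_{il}(p)$ is symplectic, and its coorientation is the symplectic one.
Choose points $p,p',q,r$ such that $p_i,p'_i,q_i,r_i$ are distinct for each $i$,
and put
\begin{align*}
C_1'&=T_{12}(p)\cup T_{34}(p)\cup T_{34}(p'),\\
C_2'&=T_{13}(q)\cup T_{42}(q),\\
C_3'&=T_{14}(r)\cup T_{23}(r).
\end{align*}
If two of these seven pieces have an index $i$ in common, then they are disjoint,
since $x_i$ takes different constant values on them. If they have no index in
common, then every torus of one meets every torus of the other, transversely and
positively. Hence $C_1',C_2',C_3'$ are disjoint connected symplectic curves with
positive nodes. By (\ref{six}), their union is dual to $[\omega]$.

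Smooth the nodes in the usual way. That is, make the two branches orthogonal by a
small isotopy \cite[Lemma 2.3]{go} and replace $z_1z_2=0$ with $z_1z_2=\eps$ in a
small ball. This gives $C=C_1\sqcup C_2\sqcup C_3$. The image of $H_1(C_k;\Z)$ in
$H_1(B;\Z)$ contains the four lattice vectors $4\,\partial/\partial x_i$. They
span a subgroup of index $64$, so $(a)$ holds.

We now choose $q$ and $r$ so that $K$ exists. Translation in $y_2$ is a free
circle action on $B$. It preserves $x_1,x_3,x_4$, and so it preserves $T_{13}(q)$
and $T_{14}(r)$. In the quotient $3$-torus, these two pieces become unions of
straight lines, on each of which $dy_1\neq0$. Suppose for a moment that
$r_1=q_1$, the other inequalities being kept. Then a line of $T_{13}(q)$ crosses
a line of $T_{14}(r)$ at a point $o$ where $(x_1,x_3,x_4)=(q_1,q_3,r_4)$. The
circle over $o$ misses the other five pieces. Take a small cylinder around $o$,
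the product of a disc in the $(y_3,y_4)$-plane with a much shorter
$y_1$-interval, and let $K$ be its preimage in $B$. Now move $r_1$ slightly away
from $q_1$. The two lines become disjoint graphs over the interval, and $K$
contains no nodes. We carry out the smoothing away from $K$.

Let $\tau$ be an increasing affine function of $y_1$ which identifies the interval
with $[0,1]$. Identify the discs with $D$ by orientation-preserving
diffeomorphisms, depending smoothly on $\tau$, which take the two graphs to
$\zeta=1$ and $\zeta=-1$. This gives $(b)$. Finally, any annulus
$\{\zeta=z(\tau)\}$ has the form $\{y_3=\alpha(y_1),\ y_4=\beta(y_1)\}$, and
\[
\omega\wedge d\big(y_3-\alpha(y_1)\big)\wedge d\big(y_4-\beta(y_1)\big)
=4\,dy_1\wedge dy_2\wedge dy_3\wedge dy_4 .
\]
This gives $(c)$.
\end{proof}

Next we double the curve $C$. Since $C$ is dual to $c_1(M)$, it is the zero set of
a positive section $g$ of $M$. We take $g$ to be the section associated with a
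tubular neighborhood $\nu C$. Thus $\nu C$ is identified with a disc bundle in
$M|_C$, the bundle $M|_{\nu C}$ is pulled back from $C$, and $g$ is the fiber
coordinate. We choose $\nu C$ so that in $K$ its fibers lie in the discs $D$ and
have the coordinate $\zeta^2-1$. Outside a small neighborhood of $K$, we take the
fibers to be $\omega$-orthogonal to $C$. Then $M$ has a trivialization over $K$ in
which
\[
g=\zeta^2-1 .
\]

The bundle $M^2$ has positive degree on each $C_k$. The circles in the
$y_2$-direction are nonzero in $H_1(B)$, so each $C_k\setminus K$ is connected.
Hence $M^2|_C$ has a positive section which equals $1$ near $C\cap K$, and this
section has at least one zero on every $C_k$. We place its zeros where the fibers
of $\nu C$ are orthogonal to $C$. Pull it back to $\nu C$, and extend it to a
section $h$ of $M^2$ over $B$ with $h=1$ on $K$. For $\delta>0$, put
\[
f_0=g^2-\delta h .
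\]

\begin{lemma}\label{double}
For all sufficiently small $\delta>0$, the section $f_0$ is positive.
\end{lemma}

\begin{proof}
Choose a compatible almost complex structure on $B$ for which $C$ is complex and
$\nabla g$ is complex linear along $C$. This is possible because $\nabla g$
preserves the orientation of the symplectic normal planes. Then $g$ and $\dbar g$
vanish on $C$, so $\dbar(g^2)=2g\,\dbar g$ vanishes to second order there. Near
$C$, the norm $|\nabla(g^2)|=2|g||\nabla g|$ is bounded below by a positive
multiple of the distance to $C$. Now apply Theorem \ref{smoothing} to the
submanifold $C$, with $G=g^2$ and $F=h$.
\end{proof}

Fix a small $\delta$, and let $\tB_0=\tB(f_0)$. On $K$ we have
\[
f_0=(\zeta^2-a^2)(\zeta^2-b^2),\qquad a=(1+\sqrt\delta)^{1/2},\quad
b=(1-\sqrt\delta)^{1/2},
\]
and we may assume that $0<b<1<a<3/2$. The part of $\tB_0$ over $K$ is
$S^1\times[0,1]\times\widetilde D$, where $\widetilde D$ is the double cover of
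$D$ branched at $\pm a$ and $\pm b$. Let $\ell\subset\widetilde D$ be the simple
closed curve lying over the segment $[-b,b]$, and let
\[
T=S^1\times\{1/2\}\times\ell\subset\tB_0 .
\]
We regard $\ell$ as a curve on the torus $T$.

\begin{lemma}\label{h1}
\begin{enumerate}
\item[$(a)$] The module $H_1(\tB_0)$ is free of rank $6$, and $[\ell]$ belongs to
a basis of it.
\item[$(b)$] The meridian of $T$ is null-homologous in $\tB_0\setminus T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside $\nu C$ the covering is trivial, with one sheet near $w=g$ and the other
near $w=-g$. Over $\nu C$, put $u=g-w$ and $v=g+w$. The equation of $\tB_0$
becomes $uv=\delta h$. Thus the preimage $\widetilde{\nu}$ of $\nu C$ is a
Lefschetz fibration over $C$ whose fiber is an annulus. Its singular fibers lie
over the zeros of $h$, and its vanishing cycles are the core circles $|u|=|v|$.
Since $h$ has a zero on every component of $C$, the projection
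$\widetilde\nu\to C$ induces isomorphisms on $H_0$ and $H_1$.

Collapsing each core circle to a point gives a map
\[
\phi:\tB_0\longrightarrow B\cup_CB
\]
to the union of two copies of $B$ glued along $C$. Compare the Mayer--Vietoris
sequences of the two spaces, each split into the part over $\nu C$ and the rest.
By the five lemma, $\phi$ induces an isomorphism on $H_1$.

Now split $B\cup_CB$ into its two copies of $B$. This gives an exact sequence
\[
H_1(C)\to H_1(B)\oplus H_1(B)\to H_1(B\cup_CB)
\stackrel{\partial}{\longrightarrow}\widetilde H_0(C)\to0 .
\]
The first map has cokernel $R^4$ by Lemma \ref{curve} $(a)$, and
$\widetilde H_0(C)=R^2$. Hence $H_1(\tB_0)\cong R^6$. The curve $\phi(\ell)$ runs
from $C_3$ to $C_2$ in one copy of $B$ and returns in the other. Therefore
$\partial\phi_*[\ell]$ is the difference of a point of $C_2$ and a point of $C_3$,
which belongs to a basis of $\widetilde H_0(C)$. This proves $(a)$.

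In the same way, the connecting homomorphism
$H_2(B\cup_CB;\Z)\to H_1(C;\Z)$ sends $\phi_*[T]$ to $\pm(\gamma_2-\gamma_3)$,
where $\gamma_k\subset C_k$ is a circle in the $y_2$-direction. Integrating $dy_2$
over the part of a cycle lying in $C_2$, we obtain a homomorphism
$H_2(\tB_0;\Z)\to\Z$ with value $\pm1$ on $[T]$. By Poincar\'e duality, some closed
oriented surface in $\tB_0$ has intersection number $1$ with $T$. Removing small
discs around the intersection points from this surface proves $(b)$.
\end{proof}

We can now produce the sections that are needed in dimension $8$.

\begin{theorem}\label{twist}
For every odd integer $j\geq1$, there is a positive section $f_j$ of $M^2$ such
that
\[
H_1(\tB(f_j))^-\cong R\oplus\Z_j .
\]
\end{theorem}

\begin{proof}
Let $\theta:[0,1]\to[0,1]$ be a smooth function equal to $0$ near $0$ and to $1$
near $1$. Let $\chi:D\to[0,1]$ be a smooth function equal to $1$ for
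$|\zeta|\leq3/2$ and to $0$ near $\partial D$. Define $f_j=f_0$ outside $K$. On
$K$, put
\[
f_j=(\zeta^2-a^2)(\zeta^2-b^2\kappa),\qquad
\kappa=1+\chi(\zeta)\big(e^{2\pi ij\theta(\tau)}-1\big).
\]
Since $\kappa=1$ near $\partial K$, the section $f_j$ is smooth. Since
$|\kappa|\leq1$, its zero set in $K$ consists of the four disjoint annuli
\[
\zeta=\pm a,\qquad \zeta=\pm b\,e^{\pi ij\theta(\tau)} .
\]
Near each of them, $f_j$ is the product of a function $\zeta-z(\tau)$ with a
nowhere vanishing function. By Lemma \ref{curve} $(c)$ and Lemma \ref{double},
the section $f_j$ is positive.

As $\tau$ goes from $0$ to $1$, the two inner branch points perform $j$ half
twists about the segment $[-b,b]$. A half twist lifts to the Dehn twist $t_\ell$
of $\widetilde D$. Hence $\tB(f_j)$ is obtained from $\tB_0$ by cutting along
$S^1\times\{1/2\}\times\widetilde D$ and regluing by
$\mathrm{id}\times t_\ell^{\pm j}$. Equivalently, a neighborhood $T\times D^2$ of
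$T$ is removed and glued back so that $\partial D^2$ represents $m\pm j\ell$,
where $m$ is the meridian of $T$ (cf.\ \cite{adk}).

By Lemma \ref{h1} $(b)$, we have $m=0$ in $H_1(\tB_0\setminus T)$. In particular,
the inclusion induces an isomorphism $H_1(\tB_0\setminus T)\cong H_1(\tB_0)$. By
Lemma \ref{h1} $(a)$,
\[
H_1(\tB(f_j))\cong H_1(\tB_0)/\langle j\ell\rangle\cong R^5\oplus\Z_j .
\]
The invariant part of this module is $H_1(B)\cong R^4$. The classification of
finitely generated modules over the principal ideal domain $R$ now shows that the
anti-invariant part is $R\oplus\Z_j$.
\end{proof}

\section{Non-K\"ahler monotone manifolds}\label{sec4}

We first describe the singular Fano fourfold. Let $Q=\CP^1\times\CP^1$, and let
$s$ be a holomorphic section of $\mathcal O(2,2)$ which is transverse to the zero
section. Its zero set $E$ is a torus on which $\mathcal O(1,1)$ has degree $4$.
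Let
\[
Y=Q\times Q,\qquad M=\mathcal O(1,1,1,1),\qquad \eta=c_1(M),
\]
so that $c_1(Y)=2\eta$. Let $\omega_Y$ be the product of the Fubini--Study forms of
area $1$; it represents $\eta$. Denote by $s_1$ and $s_2$ the pullbacks of $s$ from
the two factors. Their product $s_1s_2$ is a section of $M^2$.

The torus $E$ has area $4$. By Moser's theorem, we may identify $E\times E\subset Y$
with the symplectic torus $(B,\omega)$ of Section \ref{sec3}. The restriction of
$M$ to $B$ is then isomorphic to the bundle called $M$ there.

Let $\pi:M\to Y$ be the projection, and let $w$ be the tautological section of
$\pi^*M$. Choose a Hermitian metric on $M$. The form
\[
\Omega=\pi^*\omega_Y+i\partial\dbar|w|^2
\]
represents $\pi^*\eta$ and is K\"ahler on a sufficiently small closed disc bundle
$Z\subset M$. It restricts to $\omega_Y$ on the zero section, and the fibers are
orthogonal to the zero section. After multiplying $s$ by a small constant, we may
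assume that the hypersurface
\[
V=\{w^2=s_1s_2\}
\]
lies in the interior of $Z$. Its singular set is $B=\{w=s_1=s_2=0\}$. The
involution $w\mapsto-w$ acts on $V$ with quotient $Y$.

\begin{lemma}\label{singular}
\begin{enumerate}
\item[$(a)$] The space $V\setminus B$ is connected, and its fundamental group is
$\Z_2$. This group is generated by a loop in the transverse link $\R P^3$ of $B$.
\item[$(b)$] $H_k(V)^-=0$ for $k\neq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S=\{u^2=s\}$ be the double cover of $Q$ branched along $E$, and let $\iota$ be
its covering involution. The anticanonical bundle of $S$ is the pullback of
$\mathcal O(1,1)$. Hence $S$ is a del Pezzo surface, and it is simply connected.
The formula $w=u_1u_2$ identifies $V$ with the quotient of $S\times S$ by
$\iota\times\iota$. The fixed set of $\iota\times\iota$ is $E\times E$. It has real
codimension $4$, so its complement is simply connected. This proves $(a)$.

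The involution $w\mapsto-w$ of $V$ is induced by $\iota\times\mathrm{id}$.
Therefore
\[
H_*(V)^-\cong H_*(S)^-\otimes H_*(S)^- .
\]
Since $H_*(S)^-$ is concentrated in degree $2$, we obtain $(b)$.
\end{proof}

Choose a tubular neighborhood of $E$ in $Q$ whose fibers are orthogonal to $E$,
and identify $\mathcal O(1,1)$ on it with the pullback of its restriction to $E$.
Near $E$, the section $s$ then serves as the fiber coordinate. Taking the product
of two copies, we obtain, for a fixed small $\rho>0$, a tubular neighborhood
\[
N=\{|s_1|^2+|s_2|^2\leq\rho^2\}
\]
of $B$ in $Y$, with fiber coordinates $s_1$ and $s_2$.

Let $f$ be a positive section of $M^2|_B$. Pull it back to $N$ and extend it to a
smooth section $F$ of $M^2$ over $Y$. For small $\eps>0$, define
\[
X(f)=\{w^2=s_1s_2+\eps F\}\subset Z .
\]

\begin{theorem}\label{fano}
For all sufficiently small $\eps>0$, the following hold:
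\begin{enumerate}
\item[$(a)$] $X(f)$ is a closed symplectic submanifold of $Z$ of dimension $8$, and
$c_1(X(f))=[\Omega|_{X(f)}]$;
\item[$(b)$] $X(f)$ is simply connected; and
\item[$(c)$] $H_k(X(f))\cong H_k(Y)\oplus H_{k-2}(\tB(f))^-$ for $k\neq4$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $X=X(f)$. We apply Theorem \ref{smoothing} to the holomorphic section
$G=w^2-s_1s_2$ of $\pi^*M^2$ and to $\pi^*F$, using the complex structure of $Z$
and the Chern connection. Hypothesis $(a)$ of that theorem holds because $G$ is
transverse to zero away from $B$. Hypothesis $(b)$ holds because $\dbar G=0$ and
$G$ is a nondegenerate quadratic form in the normal coordinates $w,s_1,s_2$.
Hypothesis $(c)$ holds by the choice of $F$. Hence $X$ is the zero set of a positive
section. Since $TZ\cong\pi^*(TY\oplus M)$, the isomorphism (\ref{adj}) gives
\[
c_1(X)=\pi^*(2\eta+\eta-2\eta)=\pi^*\eta=[\Omega|_X].
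\]
This proves $(a)$.

Write $X=W\cup X'$, where $W$ is the part of $X$ over $N$ and $X'$ is the closure of
the rest. Write $V=W_0\cup V'$ in the same way. The space $V'$ is smooth, and $V$ is
transverse to $\pi^{-1}(\partial N)$. Hence, for small $\eps$, there is a
diffeomorphism $X'\cong V'$ which commutes with the involution $w\mapsto-w$. We may
assume that on the boundary it is an isomorphism of $\R P^3$-bundles over $B$. The
space $W_0$ is a bundle of cones over $B$, and $V'$ is a deformation retract of
$V\setminus B$.

Let $\Delta\subset B$ be the zero set of $f$. Over $B\setminus\Delta$, the projection
$W\to B$ is a fiber bundle. Its fiber is the Milnor fiber of the singularity
$w^2=s_1s_2$, which is homotopy equivalent to $S^2$ and has boundary $\R P^3$. The
preimage of $\Delta$ has codimension $2$ in $W$. Hence every loop in $W$ can be
pushed off this preimage, and can then be homotoped into $\partial W$. Thus
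$\pi_1(\partial W)\to\pi_1(W)$ is surjective. By van Kampen's theorem, so is
$\pi_1(X')\to\pi_1(X)$. By Lemma \ref{singular} $(a)$, the group $\pi_1(X')$ is
generated by a loop in a fiber $\R P^3$, and this loop is contractible in the
Milnor fiber. Since $W$ and $X'$ are connected, this proves $(b)$.

For $(c)$, note first that $H_k(X)^+\cong H_k(Y)$. The quotient map
$\partial W\to\partial N$ restricts on each fiber to a map $\R P^3\to S^3$ of degree
$2$, which induces an isomorphism on homology with coefficients in $R$. Hence so
does the quotient map itself, and $H_*(\partial W)^-=0$. We also have
$H_*(W_0)^-=0$, because $W_0$ deformation retracts equivariantly onto $B$. The
anti-invariant parts of the Mayer--Vietoris sequences of $X$ and $V$ therefore give
\[
H_k(X)^-\cong H_k(W)^-\oplus H_k(V')^-\cong H_k(W)^-\oplus H_k(V)^- .
\]
By Lemma \ref{singular} $(b)$, it remains to show that
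$H_k(W)^-\cong H_{k-2}(\tB(f))^-$.

The circle acts on $W$, fiberwise over $B$, by
\[
\lambda\cdot(w,s_1,s_2)=(w,\lambda s_1,\lambda^{-1}s_2).
\]
This action commutes with the involution. It is free outside its fixed set
\[
P=\{s_1=s_2=0,\ w^2=\eps f\},
\]
and $P$ is equivariantly diffeomorphic to $\tB(f)$. An orbit in a given fiber is
determined by $w$ and $\mu=|s_1|^2-|s_2|^2$. Hence the orbit space is
\[
W^*=\{\,(w,\mu)\in M|_B\times\R \mid \mu^2+4|w^2-\eps f|^2\leq\rho^4\,\}.
\]
Take $\eps$ so small that $2\eps|f|<\rho^2$. By the convexity of a ball, the maps
$(w,\mu)\mapsto(\sqrt t\,w,t\mu)$, $0\leq t\leq1$, send $W^*$ into itself. They form
an equivariant deformation retraction of $W^*$ onto $B$. Hence $H_*(W^*)^-=0$.

The Smith--Gysin sequence of a circle action which is free outside its fixed set
\cite[Chapter III, \S10]{b} is the exact sequence
\[
H_{k+1}(W^*)\to H_{k-1}(W^*,P)\to H_k(W)\to H_k(W^*).
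\]
It is natural with respect to maps commuting with the action. Taking anti-invariant
parts in this sequence and in the sequence of the pair $(W^*,P)$, we obtain
\[
H_k(W)^-\cong H_{k-1}(W^*,P)^-\cong H_{k-2}(P)^- .
\]
This proves $(c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For odd $j\geq1$, let $f_j$ be the section given by Theorem \ref{twist}, and put
$X_j=X(f_j)$. By Theorem \ref{fano}, this is a closed simply connected symplectic
$8$-manifold whose symplectic class equals $c_1$. Since $H_3(Y)=0$, we have
\[
H_3(X_j)\cong R\oplus\Z_j .
\]
For $n\geq4$, consider $X_j\times\CP^{n-4}$, with the Fubini--Study form scaled to
represent $c_1(\CP^{n-4})$. This product is simply connected and monotone. Since
$H_1(X_j)=0$, its third homology is again $R\oplus\Z_j$. Different values of $j$
therefore give different homotopy types. The third Betti number is $1$, whereas the
Betti numbers of a compact K\"ahler manifold are even in odd degrees.
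\end{proof}

\section{The characteristic numbers of $X_j$}\label{sec5}

Let $\eta_1,\ldots,\eta_4$ be the standard generators of $H^2(Y;\Z)$, so that
$\eta=\sum\eta_i$ and $\eta_i^2=0$. In rational cohomology,
$c(Y)=\prod(1+2\eta_i)=e^{2\eta}$. We write $\eta$ also for its pullback to $X_j$. By
(\ref{adj}),
\[
c(X_j)=\frac{e^{2\eta}(1+\eta)}{1+2\eta}
=1+\eta+2\eta^2-\tfrac23\,\eta^3+\tfrac{10}3\,\eta^4 .
\]
The projection $X_j\to Y$ has degree $2$, so $\eta^4[X_j]=2\cdot4!=48$. Hence
\[
c_1^4=48,\quad c_1^2c_2=96,\quad c_2^2=192,\quad c_1c_3=-32,\quad c_4=160 .
\]
The same computation applies to the double cover of $Y$ branched along a smooth
complex hypersurface of multidegree $(2,2,2,2)$. Thus every $X_j$ has the Chern
numbers of this Fano fourfold.

Since $\tB(f_j)$ is connected, $H_0(\tB(f_j))^-=0$. Theorem \ref{fano} then gives
$b_1(X_j)=0$, $b_2(X_j)=4$ and $b_3(X_j)=1$. The Euler characteristic is $160$, so
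$b_4(X_j)=152$.

\begin{remarks}
{\rm
(1) The manifold $X_j$ is the double cover of $Y=(\CP^1)^4$ branched along
$\{s_1s_2+\eps F=0\}$. By Theorem \ref{smoothing} with $G=-s_1s_2$, this branch set is
a symplectic hypersurface dual to $c_1(Y)$. Since $Y$ is simply connected, the double
cover is determined by its branch set. Hence $(\CP^1)^4$ contains infinitely many
symplectic anticanonical hypersurfaces, no two of which are smoothly isotopic.

(2) The construction needs the singular set $B$ to have real dimension at least $4$.
In the analogous construction of a $6$-manifold, $B$ is a surface and the zero set of
$f$ is a finite set, so nothing new is obtained. We do not know whether a non-K\"ahler
monotone $6$-manifold exists.

(3) We do not know whether $X_j$ carries a non-K\"ahler complex structure, or whether
the Betti numbers of simply connected monotone manifolds of a fixed dimension can be
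unbounded.
}
\end{remarks}

\begin{thebibliography}{99}

\bibitem{am}
M. Artin and D. Mumford,
{\em Some elementary examples of unirational varieties which are not rational},
Proc. London Math. Soc. (3) {\bf 25} (1972), 75--95.

\bibitem{adk}
D. Auroux, S. K. Donaldson and L. Katzarkov,
{\em Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic
plane curves},
Math. Ann. {\bf 326} (2003), 185--203.

\bibitem{b}
G. E. Bredon,
{\em Introduction to compact transformation groups},
Academic Press, New York, 1972.

\bibitem{d}
S. K. Donaldson,
{\em Symplectic submanifolds and almost-complex geometry},
J. Differential Geom. {\bf 44} (1996), 666--705.

\bibitem{fp}
J. Fine and D. Panov,
{\em Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle},
Geom. Topol. {\bf 14} (2010), 1723--1763.

\bibitem{fs}
R. Fintushel and R. Stern,
{\em Symplectic surfaces in a fixed homology class},
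J. Differential Geom. {\bf 52} (1999), 203--222.

\bibitem{gi}
E. Giroux,
{\em Remarks on Donaldson's symplectic submanifolds},
Pure Appl. Math. Q. {\bf 13} (2017), 369--388.

\bibitem{go}
R. E. Gompf,
{\em A new construction of symplectic manifolds},
Ann. of Math. (2) {\bf 142} (1995), 527--595.

\bibitem{kmm}
J. Koll\'ar, Y. Miyaoka and S. Mori,
{\em Rational connectedness and boundedness of Fano manifolds},
J. Differential Geom. {\bf 36} (1992), 765--779.

\bibitem{k}
M. Korkmaz,
{\em Noncomplex smooth $4$-manifolds with Lefschetz fibrations},
Internat. Math. Res. Notices (2001), no. 3, 115--128.

\bibitem{lp}
N. Lindsay and D. Panov,
{\em $S^1$-invariant symplectic hypersurfaces in dimension $6$ and the Fano condition},
J. Topol. {\bf 12} (2019), 221--285.

\bibitem{mc}
D. McDuff,
{\em Symplectic manifolds with contact type boundaries},
Invent. Math. {\bf 103} (1991), 651--671.

\bibitem{oo}
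H. Ohta and K. Ono,
{\em Notes on symplectic $4$-manifolds with $b_2^+=1$, II},
Internat. J. Math. {\bf 7} (1996), 755--770.

\bibitem{os}
B. Ozbagci and A. I. Stipsicz,
{\em Noncomplex smooth $4$-manifolds with genus-$2$ Lefschetz fibrations},
Proc. Amer. Math. Soc. {\bf 128} (2000), 3125--3128.

\bibitem{p}
A. Pieloch,
{\em Fundamental groups of rationally connected symplectic manifolds},
arXiv:2212.07882.

\bibitem{r}
A. G. Reznikov,
{\em Symplectic twistor spaces},
Ann. Global Anal. Geom. {\bf 11} (1993), 109--118.

\end{thebibliography}
\end{document}
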